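\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H_N}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathsf M}
\newcommand{\dd}{\mathrm d}
\newcommand{\ic}{\mathrm i}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{convention}{Convention}
\numberwithin{equation}{section}

\begin{document}

\title[Complex cubic multi-matrix ensembles]{Topological expansion in the complex cubic\\ multi-matrix ensembles}
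\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study any number of $N\times N$ matrices with a cubic potential of complex strength $u$, coupled by an arbitrary ferromagnetic quadratic form. This class contains the Ising model, the ferromagnetic Potts models, and lattice strings in any dimension on random triangulations. We prove that the regularized partition function has no zeros in the half-plane $\im u\ge0$ for any $N$. The free energy and the correlation functions admit a complete topological expansion for all $u$ with $\im u>0$, however large, and for real $u$ up to the critical point. The remainders obey $(2g)!$ bounds, so the expansion is exponentially accurate. The generating functions of all genera continue analytically to one doubly slit plane. At and beyond the critical point the free energy still converges. The proofs use no integrable structure. They are based on a stochastic Riccati flow in a product of matrix half-planes and on polynomial approximation.
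\end{abstract}

\keywords{cubic random matrix model, multi-matrix model, partition function, topological expansion, Potts model, complex Langevin equation.}
\subjclass[2020]{60B20, 15B52, 05C30, 60H10}

\maketitle

\section{Introduction}

This work takes its starting point in the study of the complex cubic ensemble by Barhoumi, Bleher, Dea\~no, and Yattselev \cite{BBDY}. That paper belongs to a project, begun in \cite{BD1,BD2,BDY}, which seeks the large $N$ behavior of the partition function and the correlation functions attached to the divergent integral
\begin{equation}\label{one}
\int_{\HH}e^{-N\Tr\left(\frac12M^2-uM^3\right)}\dd M
\end{equation}
over the space $\HH$ of $N\times N$ Hermitian matrices. As in the work of David \cite{Dav}, the integral is given a meaning by moving the contour into the complex domain. Bleher and Dea\~no \cite{BD1} proved that the resulting free energy has a \emph{topological expansion}
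\begin{equation}\label{top}
\F_N(u)\sim\sum_{g=0}^\infty \frac{F^{(2g)}(u)}{N^{2g}},\qquad 0\le u<3^{1/4}/18,
\end{equation}
in which $F^{(2g)}$ enumerates $3$-valent graphs, or dually triangulations, of genus $g$. Thus the contour integral is a non-perturbative definition of the sum over surfaces of all genera. The critical point was treated in \cite{BD2}, the complex one-cut region in \cite{BDY}, and the two-cut region in \cite{BBDY}, see also \cite{BBDY2}. These results rest on orthogonal polynomials, $S$-curves, and Riemann--Hilbert analysis. Guionnet, Kozlowski, and Little \cite{GKL} later obtained expansions for general complex one-cut potentials, again for a single gas of eigenvalues.

Integral \eqref{one} describes surfaces without matter. Matter is introduced by taking $q$ matrices $M=(M_1,\ldots,M_q)$ with the weight $e^{-S(M)}$, where
\begin{equation}\label{S}
S(M)=N\Tr\Big(\frac12\sum_{a,b=1}^qC_{ab}M_aM_b-u\sum_{a=1}^qM_a^3-\sum_{a=1}^qH_aM_a\Big).
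\end{equation}
Here $C$ is a positive definite $q\times q$ matrix and the $H_a$ are auxiliary sources. We assume only that the interaction is ferromagnetic, that is, $C_{ab}\le0$ for $a\ne b$. This covers the Ising model of Boulatov and Kazakov \cite{BK}, the Potts models of Kazakov \cite{Kaz}, open and closed matrix chains, and the matrix $\phi^3$ field on any finite graph. For a general $C$ no reduction to eigenvalues is known, and the tools listed above are not available.

These ensembles have mostly been studied as formal power series in $u$, see \cite{Eyn}. For genuine integrals over several matrices with a general interaction, Guionnet and Maurel-Segala \cite{GM,MS} proved the topological expansion at small real couplings, under a convexity assumption or with a cutoff on the norms. The planar free energy of the quartic Ising model was obtained by Duits, Hayford, and Lee \cite{DHL} through the integrable structure of the two-matrix model. The weight $e^{-S}$ is complex, and the couplings of interest, those near the critical point, are not small.

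The goal of this work is to prove \eqref{top} for the whole class \eqref{S}. We obtain it for the free energy and all mixed correlation functions, in the entire half-plane $\im u>0$ and on the entire subcritical interval of the real line. We do not need to know the position of the critical point or the type of the singularity there. We also show that the partition function never vanishes when $\im u\ge0$, and that the free energy has a limit at every real $u$.

The proof starts from the complex Langevin equation of Parisi and Klauder \cite{Par,Kla}, which Bernard and Savage \cite{BS} applied numerically to the scalar $\ic\phi^3$ model. For one matrix and a real cubic coefficient this is the Riccati diffusion of Allez and Dumaz \cite{AD}. In that case Fyodorov and Le Doussal \cite{FLD} and Fyodorov \cite{Fyo} recently linked its stationary law to the complex cubic ensemble. The invariant matrix half-plane, the contraction, and a scalar-source form of identity \eqref{char} below appear in their work, partly at the physical level of rigor. We show that this structure survives a complex coefficient $u$ and any ferromagnetic coupling. As a result, the stationary solution is a matrix Nevanlinna function of $u$, whose Taylor coefficients are given by the tree expansion of Parisi and Wu \cite{PW}. This positivity lets the perturbation series control arbitrarily large couplings. The expansion in $N^{-2}$ is then extracted by an adaptation of the polynomial method of Chen, Garza-Vargas, Tropp, and van Handel \cite{CGTV,CGV}. The paper is organized as follows.
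\begin{itemize}
\item In Section~\ref{s:reg} we regularize the integrals and recall their formal series.
\item In Section~\ref{s:main} we state the main results.
\item In Sections~\ref{s:flow} and~\ref{s:R} we construct the stationary solution and study its Nevanlinna measures.
\item In Sections~\ref{s:aa} and~\ref{s:real} we prove the topological expansion and the convergence on the real line.
\end{itemize}

\section{Regularization and Formal Series}\label{s:reg}

\begin{definition}
A real symmetric positive definite matrix $C$ is called ferromagnetic if $C_{ab}\le0$ for all $a\ne b$.
\end{definition}

For such a matrix the entries of $e^{-sC}$, $s\ge0$, are non-negative, and so are those of $G:=C^{-1}=\int_0^\infty e^{-sC}\dd s$. We put
\begin{equation}\label{ell}
\ell_a:=\sum_bG_{ab}>0,\qquad \Lambda:=\max_a\ell_a,\qquad\text{so that}\quad \sum_bC_{ab}\ell_b=1.
\end{equation}
The Potts model corresponds to $G_{ab}=1+(\nu-1)\delta_{ab}$ with $\nu>1$. A magnetic field multiplies $C$ on both sides by a positive diagonal matrix, which keeps it ferromagnetic. Surfaces mapped into a finite graph with Laplacian $\Delta$ correspond to $C=m^2-\Delta$. In that case $\Lambda=m^{-2}$ for every graph.

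\begin{convention}
Unless stated otherwise, $C$ is ferromagnetic and $H=0$. We write $\tr=N^{-1}\Tr$, $\im A=(A-A^*)/2\ic$, $(CM)_a=\sum_bC_{ab}M_b$, and $\C_+=\{\im u>0\}$. Scalars are identified with scalar matrices. An inequality such as $\im H\ge0$ means that each component is positive semidefinite. The symbol $\|A\|$ is the operator norm and $\|A\|_p=(\E\|A\|^p)^{1/p}$. The letter $c$ denotes positive constants independent of $N$, which may change from line to line.
\end{convention}

For $u$ in the sector $\Sigma:=\{u\neq0:-\pi/4<\arg u<5\pi/4\}$ and any complex matrices $H_a$, define
\begin{equation}\label{Xi}
\Xi_N(u,H):=\int_{e^{\ic\phi}\HH^q}e^{-S(M)}\dd M,\qquad \phi:=\frac13\Big(\frac\pi2-\arg u\Big).
\end{equation}
On this contour the cubic term is purely imaginary and the quadratic term has positive real part. The substitution $M=(\ic/u)^{1/3}X$ shows that \eqref{Xi} is holomorphic in $u\in\Sigma$ and entire in $H$. So it is the analytic continuation of the convergent integral over $\HH^q$ from the ray $u\in\ic\R_+$. It extends continuously to $\overline\C_+$, with the Gaussian value at $u=0$. The same holds with a polynomial $f$ of the matrix entries inserted. We write $\Xi_N(u)=\Xi_N(u,0)$ and
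\[
\langle f\rangle_N(u):=\frac1{\Xi_N(u)}\int_{e^{\ic\phi}\HH^q} fe^{-S}\dd M .
\]
When $q=1$ and $u>0$, the eigenvalues run over $e^{\pi\ic/6}\R$. This line can be deformed into the contour from $-\infty$ to $e^{\pi\ic/3}\infty$, so \eqref{Xi} is the regularization of \cite{BBDY} up to a constant factor.

An \emph{observable of degree $d$} is a product $O$ of normalized traces $\tr(M_{a_1}\cdots M_{a_j})$ of non-empty words of total length $d$. Taking absolute values gives
\begin{equation}\label{crude}
\frac{|\Xi_N(u)|}{\Xi_N(0)}\le(\cos2\phi)^{-qN^2/2},\qquad
\Big|\int_{e^{\ic\phi}\HH^q} Oe^{-S}\dd M\Big|\le e^{cN^2}\,\Xi_N(0).
\end{equation}
The second bound holds for $O=1$ as well. It is uniform for $u$ in closed subsectors of $\Sigma$ and bounded $\|H_a\|$.

We shall need a shift of the variables. Let $u>0$, $\xi\in[0,\infty)^q$, and $C^\xi:=C+6u\diag(\xi)$. Replacing $M_a$ by $M_a-\xi_a$ gives
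\begin{equation}\label{shift}
\Xi_N(u,H;C)=e^{-N\sum_a\Tr\left(\frac12\xi_a(C\xi)_a+u\xi_a^3+\xi_aH_a\right)}\,\Xi_N\big(u,H+C\xi+3u\xi^2;C^\xi\big),
\end{equation}
where $\xi^2=(\xi_a^2)$. The contour may be shifted because $C^{\theta\xi}$ is positive definite for $\theta\in[0,1]$, so that the integrand keeps its Gaussian decay. Only the positive definiteness of $C$ is used here.

Let $u\to0$ along $\ic\R_+$ with $N$ fixed. Taylor's formula and Wick's theorem, see \cite{Eyn}, give the asymptotic series
\begin{equation}\label{formal}
\begin{aligned}
\F_N(u):=\frac1{qN^2}\log\frac{\Xi_N(u)}{\Xi_N(0)}&\sim\sum_{g\ge0}N^{-2g}F^{(2g)}(u),\\
\langle O\rangle_N(u)&\sim\sum_{g\ge0}N^{-2g}W_O^{(2g)}(u).
\end{aligned}
\end{equation}
At this stage the right-hand sides are only formal power series in $u$. Their coefficients are real polynomials in $N^{-2}$. In the second series the coefficient of $u^n$ has degree at most $n+d$. The coefficient of $u^{2j}$ in $F^{(2g)}$ equals
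\begin{equation}\label{weight}
\frac1{q\,(2j)!}\sum_{\mathfrak m}w(\mathfrak m),\qquad w(\mathfrak m):=\sum_{\sigma}\prod_{\text{edges }xy}G_{\sigma(x)\sigma(y)}.
\end{equation}
Here $\mathfrak m$ runs over the connected ribbon graphs of genus $g$ obtained by pairing the labeled half-edges of $2j$ labeled $3$-valent vertices, and $\sigma$ runs over all assignments of spins $1,\dots,q$ to the vertices.

\begin{definition}
The critical point $u_c$ is the radius of convergence of the planar series $F^{(0)}$. We set $\Omega:=\C\setminus\{u\in\R:|u|\ge u_c\}$.
\end{definition}

Summing the spins along a spanning tree gives $G_{11}^{3j}\le w(\mathfrak m)\le q\Lambda^{3j}$. Comparison with the one-matrix model then yields
\begin{equation}\label{uc}
\Lambda^{-3/2}\,3^{1/4}/18\le u_c<\infty.
\end{equation}

\section{Main Results}\label{s:main}

We begin with a theorem of Lee--Yang type, which makes the free energy well defined.

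\begin{theorem}\label{thm:LY}
Let $N\ge1$, $\im u\ge0$, and $\im H\ge0$. Then $\Xi_N(u,H)\ne0$. Moreover,
\begin{equation}\label{mono}
|\Xi_N(u,H+\ic J)|\le|\Xi_N(u,H)|\qquad\text{for all } J\in\HH^q,\ J\ge0.
\end{equation}
Conversely, if $C$ is positive definite and \eqref{mono} holds for some $N$ and all such $u,H,J$, then $C$ is ferromagnetic.
\end{theorem}

From now on $\F_N$ is the continuous branch on $\overline\C_+$ with $\F_N(0)=0$. The next proposition replaces the complex weight by a probability measure, simultaneously for all $u\in\C_+$.

\begin{proposition}\label{prop:R}
For every $N$ there exist random Hermitian matrices $X_a$ and random measures $R_a$ on $\R$, with values in the positive semidefinite $N\times N$ matrices, such that
\begin{equation}\label{master}
\langle f\rangle_N(u)=\E f(\M(u)),\qquad \M_a(u)=X_a+\int_\R\frac{u\,\dd R_a(x)}{1-ux},
\end{equation}
for every $u\in\C_+$ and every polynomial $f$ of the matrix entries.
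\end{proposition}

Theorem~\ref{thm:LY} is proved in Section~\ref{s:flow} and Proposition~\ref{prop:R} in Section~\ref{ss:R}. Our main result is the following.

\begin{theorem}\label{thm:top}
The series $F^{(2g)}$ and $W_O^{(2g)}$ converge for $|u|<u_c$ and continue holomorphically to $\Omega$. For every compact set $E\subset\C_+\cup(-u_c,u_c)$ and every observable $O$ there is a constant $c$ such that
\begin{equation}\label{main}
\Big|\F_N(u)-\sum_{g=0}^{k-1}\frac{F^{(2g)}(u)}{N^{2g}}\Big|+
\Big|\langle O\rangle_N(u)-\sum_{g=0}^{k-1}\frac{W_O^{(2g)}(u)}{N^{2g}}\Big|\le\frac{c^{k+1}(2k)!}{N^{2k}}
\end{equation}
for all $u\in E$, $N\ge1$, and $k\ge0$. If $E\subset\C_+$, then $c$ depends only on $E$, $\Lambda$, and the degree of $O$. In particular, it does not depend on the number of matrices.
\end{theorem}

The factor $(2k)!$ is the growth predicted for string perturbation theory by Shenker \cite{She}. Taking $k$ to be a small multiple of $N$ makes the error exponentially small in $N$. In particular, $\im\F_N(u)$ is exponentially small for real $|u|<u_c$. For $C=m^2-\Delta$, the last claim says that the $1/N$ expansion of the lattice matrix $\phi^3$ theory holds uniformly in the volume at every coupling in $\C_+$. Theorem~\ref{thm:top} is proved in Section~\ref{s:aa}, with a moment estimate supplied by Section~\ref{ss:growth}.

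The leading order persists on the rest of the real line.

\begin{theorem}\label{thm:real}
The limit $\lim_{N\to\infty}\F_N(u)$ exists and is finite for every $u\in\R$. For almost every $u$ it equals $F^{(0)}(u+\ic0)$.
\end{theorem}

Finally, the planar free energy is a Markov function for every choice of matter in the class.

\begin{proposition}\label{prop:Markov}
There is a finite positive measure $\varrho$ on $[0,u_c^{-2}]$ such that
\[
F^{(0)}(u)=\int\frac{u^2\,\dd\varrho(x)}{1-u^2x},\qquad u\in\Omega.
\]
Consequently, the planar partition functions \eqref{weight} are log-convex in $j$, and their consecutive ratios increase to $u_c^{-2}$.
\end{proposition}

Theorem~\ref{thm:real} is proved in Section~\ref{s:real} and Proposition~\ref{prop:Markov} in Section~\ref{ss:Markov}.

For $q=1$ and $C=1$, the parameter of \cite{BBDY} is $t=\frac14(3u)^{-4/3}$, and $\overline\C_+$ becomes the sector $-4\pi/3\le\arg t\le0$. The two-cut region lies in the complementary sector. We prove nothing about its analogue for $q\ge2$. The corrections to the limit in Theorem~\ref{thm:real} for $|u|\ge u_c$, including the double scaling limit, are also left open.

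\section{Riccati Flow}\label{s:flow}

In this section we prove Theorem~\ref{thm:LY}. Let $\im u>0$ and $\im H\ge0$. Consider
\begin{equation}\label{SDE}
\dd M_a=\big(3uM_a^2-(CM)_a+H_a\big)\dd t+\dd B_a
\end{equation}
for complex matrices $M_a$, where $B:\R\to\HH^q$ is a continuous path. This is an ordinary differential equation for $M-B$. Denote its flow from time $s$ to time $t$ by $\Phi_{s,t}$. Wherever the flow exists, it is holomorphic in $u$ and in the initial point.

\subsection{Invariant Half-Planes}
Put $\T_\delta:=\{M:\im M_a>-\delta\ell_a\text{ for all }a\}$.

\begin{lemma}\label{lem:flow}
Let $0\le\delta\le\im u/(6|u|^2\Lambda^2)$ and $t>0$. Then $\Phi_{0,t}$ is defined on $\overline\T_\delta$ and maps it into itself. If $\delta>0$, the image is a relatively compact subset of $\T_\delta$.
\end{lemma}

\begin{proof}
\emph{Invariance.} Let $Y_a=\im M_a+\delta\ell_a$. The identity $M^2=M^*M+2\ic(\im M)M$ gives
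\[
\im(uM^2)=(\im u)M^*M+u(\im M)M+\bar uM^*(\im M).
\]
Using \eqref{ell}, we obtain
\begin{equation}\label{Y}
\dot Y_a=Y_aA_a+A_a^*Y_a+\sum_{b\ne a}|C_{ab}|Y_b+P_a,\qquad A_a:=3uM_a-C_{aa}/2,
\end{equation}
where
\[
P_a:=3(\im u)M_a^*M_a-3\delta\ell_a(uM_a+\bar uM_a^*)+\delta+\im H_a.
\]
Completing the square shows that $P_a\ge\delta-3\delta^2\ell_a^2|u|^2/\im u\ge\delta/2$. Let $\partial_t\Psi_a(s,t)=\Psi_a(s,t)A_a(t)$ and $\Psi_a(s,s)=1$. Then \eqref{Y} reads
\begin{multline}\label{Duhamel}
Y_a(t)=\Psi_a(0,t)^*Y_a(0)\Psi_a(0,t)\\
+\int_0^t\Psi_a(s,t)^*\Big(P_a(s)+\sum_{b\ne a}|C_{ab}|Y_b(s)\Big)\Psi_a(s,t)\dd s.
\end{multline}
Regard this as a linear Volterra system for $Y$. Every term of its Neumann series is positive semidefinite. Hence $Y\ge0$ as long as the solution exists.

\emph{Bound on the norm.} Put $D_a=B_a-\ic(1+\delta\Lambda)$, $L_a=M_a-D_a$, and $Q_a=-L_a^{-1}$. Then $\im L_a\ge1$ and
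\begin{equation}\label{imQ}
\im Q_a=Q_a^*(\im L_a)Q_a=Q_a(\im L_a)Q_a^*>0.
\end{equation}
Let $\ep(t)\in(0,1]$ be the smallest of the eigenvalues of all the matrices $\im Q_a(t)$. Then $\|L_a\|\le1/\ep$. Since $\dot Q_a=Q_a\dot L_aQ_a$, we have
\begin{multline}\label{Qdot}
\dot Q_a=3u(1-Q_aD_a)(1-D_aQ_a)+Q_a\big(H_a-(CD)_a\big)Q_a\\
+\Big(\sum_bC_{ab}\Big)Q_a+\sum_{b\ne a}|C_{ab}|\,Q_a(L_b-L_a)Q_a.
\end{multline}
Take an index $a$ and a unit vector $v$ with $v^*(\im Q_a)v=\ep$. By \eqref{imQ}, both $|Q_av|$ and $|Q_a^*v|$ are at most $\sqrt\ep$. The condition $\im(-L^{-1})\ge\ep$ is equivalent to $\im L\ge\ep L^*L$, which defines a convex set. So this condition holds on the whole segment from $L_a$ to $L_b$. Differentiating along the segment at $L_a$ gives
\[
\im\big(v^*Q_a(L_b-L_a)Q_av\big)\ge0.
\]
Therefore \eqref{Qdot} implies that $\im(v^*\dot Q_av)\ge3\im u-c\sqrt\ep$ on any bounded time interval, with $c$ independent of the initial point.

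The right derivative of $\ep$ is the minimum of the left-hand side over all such pairs $(a,v)$. It is thus at least $\im u$ whenever $\ep\le\ep_0:=(2\im u/c)^2$. Consequently,
\[
\ep(t)\ge\min\{\ep_0,\ \ep(0)+t\im u\}.
\]
So the solution never blows up, and on $[t/2,t]$ it is bounded independently of the initial point. Then the $\Psi_a(s,t)^{-1}$ are also bounded for $s\in[t/2,t]$, and \eqref{Duhamel} gives $Y_a(t)\ge c\delta$. This proves relative compactness.
\end{proof}

\subsection{Stationary Solution}\label{ss:stat}
Now let the $B_a$ be independent two-sided Brownian motions in $\HH$, normalized by $\E(\Tr AB_a(t))^2=2|t|N^{-1}\Tr A^2$ for $A\in\HH$. Fix $\delta>0$ as in Lemma~\ref{lem:flow}. A Cayley transform maps $\T_\delta$ onto a bounded domain. By the theorem of Earle and Hamilton \cite{EH}, a holomorphic self-map of a bounded domain in $\C^n$ with relatively compact image has Lipschitz constant less than $1$ in the Carath\'eodory--Reiffen distance. This distance induces the usual topology.

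Let $\kappa_n<1$ be the Lipschitz constant of $\Phi_{-n,-n+1}$, and let $\Delta_n<\infty$ be the diameter of its image. The pairs $(\kappa_n,\Delta_n)$ are independent and identically distributed. The sets $\Phi_{-n,0}(\T_\delta)$ are nested and relatively compact. Their diameters are at most $\kappa_1\cdots\kappa_{n-1}\Delta_n$, so they tend to zero in probability and, being monotone, almost surely. Hence these sets shrink to a random point
\begin{equation}\label{limit}
\M(u,H)=\lim_{n\to\infty}\Phi_{-n,0}(M^{(n)}),
\end{equation}
which is the same for all choices of $M^{(n)}\in\T_\delta$. Taking $M^{(n)}=0$ and using Lemma~\ref{lem:flow} with $\delta=0$, we see that $\im\M(u,H)\ge0$.

\subsection{Proof of Theorem~\ref{thm:LY}}
We claim that
\begin{equation}\label{char}
\Xi_N(u,H+\ic J)=\Xi_N(u,H)\,\E\, e^{\ic N\sum_a\Tr J_a\M_a(u,H)},\qquad J\ge0.
\end{equation}

First let $u\in\ic\R_+$. Then the contour is $\HH^q\subset\T_\delta$, and $e^{-S}$ is a Schwartz function on it. Put $f(M)=e^{\ic N\sum\Tr J_aM_a}$ and $f_t(M)=\E f(\Phi_{0,t}(M))$. These functions are holomorphic in $\T_\delta$ and bounded uniformly in $t$. By Cauchy's estimates, their derivatives of each order are uniformly bounded on $\HH^q$. By Vitali's theorem, these derivatives are continuous in $t$.

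We have $f_{t+s}(M)=\E f_t(\Phi_{0,s}(M))$. Apply It\^o's formula up to the exit from a small ball around $M$, which happens before time $s$ with probability $o(s)$. The drift in \eqref{SDE} is $-N^{-1}\nabla S$, where the gradient refers to the trace inner product on $\HH^q$. As $f_t$ is holomorphic, we get
\[
\partial_tf_t=N^{-1}(\Delta f_t-\nabla S\cdot\nabla f_t)=N^{-1}e^S\operatorname{div}(e^{-S}\nabla f_t)\qquad\text{on }\HH^q.
\]
This is at first a right derivative. It is a true derivative since it is continuous in $t$. Hence $\int_{\HH^q}f_te^{-S}\dd M$ does not depend on $t$. By \eqref{limit}, $f_n(M)\to\E f(\M(u,H))$ for every $M$. Dominated convergence now gives \eqref{char}.

For general $u\in\C_+$, the expectation in \eqref{char} is the limit of the functions $\E f(\Phi_{-n,0}(0))$. These are holomorphic in $u$ and bounded by $1$. So both sides of \eqref{char} are holomorphic in $\C_+$, and the identity holds there.

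Inequality \eqref{mono} follows for $u\in\C_+$, and for real $u$ by continuity. If $\Xi_N(u,H)=0$, then \eqref{mono} shows that the entire function $J\mapsto\Xi_N(u,H+\ic J)$ vanishes on an open subset of $\HH^q$, and hence identically. This is impossible, since it is the Fourier--Laplace transform of a non-zero function with Gaussian decay.

For the converse, apply \eqref{shift} with $\xi_a=s/(6u)$, $s>0$. The modulus of the prefactor does not depend on $\im H$. So \eqref{mono} passes from $C$ to $C+s$ for all $u>0$, and then to $u=0$ by continuity. At $u=0$ and $H_a=\ic y_a$ it says that $\sum_{a,b}[(C+s)^{-1}]_{ab}y_ay_b$ is non-decreasing in each variable on $[0,\infty)^q$. Thus the entries of $(C+s)^{-1}=s^{-1}-s^{-2}C+\mathcal O(s^{-3})$ are non-negative. Letting $s\to\infty$ gives $C_{ab}\le0$ for $a\ne b$. \qed

\section{Measures $R_a$}\label{s:R}

In this section and the next, $H=0$. We use two standard facts. First, a GUE matrix $\mathsf X$ with density proportional to $e^{-N\Tr \mathsf X^2/2}$ satisfies
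\begin{equation}\label{GUE}
\|\mathsf X\|_p\le c_0(1+p/N)^{1/2},\qquad p\ge1,
\end{equation}
with an absolute constant $c_0$. This follows from the boundedness of $\E\|\mathsf X\|$ and Gaussian concentration. Second, if $R$ is a positive matrix measure and $|f_1|\le f_2$, then $\|\int f_1\dd R\|\le\|\int f_2\dd R\|$ by the Cauchy--Schwarz inequality.

\subsection{Proof of Proposition~\ref{prop:R}}\label{ss:R}
Let $X(s)=\int_{-\infty}^se^{-(s-r)C}\dd B(r)$ be the stationary solution of \eqref{SDE} at $u=0$, and put $X=X(0)$. Each $X_a(s)$ has the law of $G_{aa}^{1/2}\mathsf X$. For a positive integer $T$, the solution of \eqref{SDE} started from $X(-T)$ at time $-T$ satisfies
\begin{equation}\label{mild}
M_a(s)=X_a(s)+3u\sum_b\int_{-T}^s\big(e^{-(s-r)C}\big)_{ab}M_b(r)^2\dd r.
\end{equation}
Denote its value at time $0$ by $M^T(u)$. By Lemma~\ref{lem:flow}, this function is holomorphic in $\C_+$ and has non-negative imaginary part there. It is also holomorphic in a random neighborhood of $u=0$, with Hermitian Taylor coefficients $M^{T,n}$. Apply the Nevanlinna representation of matrix functions \cite{GT} in the variable $1/u$. It gives compactly supported positive matrix measures $R_a^T$ such that
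\[
M_a^T(u)=X_a+\int\frac{u\,\dd R_a^T(x)}{1-ux},\qquad \int x^n\dd R_a^T(x)=M_a^{T,n+1}.
\]

Iterating \eqref{mild} expresses $M_a^{T,n}$ as a sum over the plane binary trees with $n$ internal nodes, of which there are at most $4^n$. Each tree contributes an ordered product of $n+1$ matrices $X_b(r)$, integrated against a positive deterministic measure on the indices and times of the nodes. This measure increases with $T$, and its mass is at most $(3\Lambda)^n$. By H\"older's inequality and \eqref{GUE}, $M_a^{T,n}$ converges in every $L^p$ as $T\to\infty$. The limit $\M_a^{[n]}$ satisfies
\begin{equation}\label{tree}
\big\|\M_a^{[n]}\big\|_p\le(12\Lambda)^n\Big(c_0^2\Lambda\Big(1+\frac{p(n+1)}N\Big)\Big)^{(n+1)/2}.
\end{equation}

Choose a deterministic subsequence of $T$ along which all the $M^{T,n}$ converge almost surely. By \eqref{limit}, almost surely $M^T(u)$ also converges at all rational points of $\C_+$. Along this subsequence each moment of $R_a^T$ stays bounded, and all weak limit points have the same Cauchy transform. So $R_a^T$ converges weakly to a positive matrix measure $R_a$, and
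\begin{equation}\label{moments}
\int x^n\dd R_a(x)=\M_a^{[n+1]}.
\end{equation}
For each $u\in\C_+$, the tuple $\M(u)$ in \eqref{master} equals $\M(u,0)$ almost surely. Since
\begin{equation}\label{kernel}
\Big|\frac u{1-ux}\Big|\le\Upsilon(u):=1+\frac{|u|^2}{\im u},\qquad x\in\R,
\end{equation}
its norm has finite moments of all orders. We may therefore differentiate \eqref{char} at $J>0$ and let $J\to0$. This gives \eqref{master}. \qed

\smallskip
For $u\in\ic\R_+$ we have $|1-ux|\ge1$. So \eqref{moments} shows that $X_a+\sum_{n\ge1}u^n\M_a^{[n]}$ is an asymptotic series for $\M_a(u)$ in every $L^p$. Asymptotic series are unique, and hence
\begin{equation}\label{match}
\E\, O\Big(X+\sum_{n\ge1}u^n\M^{[n]}\Big)=\sum_{g\ge0}N^{-2g}W_O^{(2g)}(u)
\end{equation}
as formal power series in $u$.

\subsection{Proof of Proposition~\ref{prop:Markov}}\label{ss:Markov}
Consider the ensembles with matrices $C_s=C+s\diag(\ell)$, $s\ge0$. Let $\rho_{a,s}=\E\tr R_a$ be the corresponding positive measures. Integration by parts gives $3u\langle\tr M_a^2\rangle_N=\langle\tr(C_sM)_a\rangle_N$. So \eqref{ell} and \eqref{master} imply that
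\[
\sum_a\ell_a\langle\tr M_a^2\rangle_N=\frac13\sum_a(1+s\ell_a^2)\int\frac{\dd\rho_{a,s}(x)}{1-ux}.
\]
The left-hand side, minus its value at $u=0$, equals $-2q\,\partial_s\F_N$. The coefficient $a_j(s,N)$ of $u^{2j}$ in the series of $\F_N$ tends to $0$ as $s\to\infty$, by \eqref{weight}. Therefore
\[
a_j(0,N)=\frac1{6q}\sum_a\int_0^\infty(1+s\ell_a^2)\int x^{2j}\dd\rho_{a,s}(x)\,\dd s,\qquad j\ge1.
\]
Thus $(a_{j+1}(0,N))_{j\ge0}$ is the moment sequence of a positive measure on $[0,\infty)$. This property is preserved as $N\to\infty$. By the definition of $u_c$, the support of the limiting measure has maximum $u_c^{-2}$. All the claims follow. \qed

\subsection{Growth of the Moments}\label{ss:growth}

\begin{definition}
A number $K>0$ is admissible if for every integer $p\ge1$ there is $A\ge1$ such that
\begin{equation}\label{adm}
\Big\|\int x^m\dd R_a(x)\Big\|_p\le AN^AK^m
\end{equation}
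for all $a$, all even $m\ge0$, and all positive integers $N\ge Am$.
\end{definition}

By \eqref{tree}, the number $K_0:=17c_0\Lambda^{3/2}$ is admissible, with $A$ depending only on $p$ and $\Lambda$. This is enough for $u\in\C_+$. To reach the critical point we need the sharp value.

\begin{proposition}\label{prop:adm}
Every $K>1/u_c$ is admissible.
\end{proposition}

The proof uses a version for ribbon graphs of the planarization theorem of Djidjev and Venkatesan \cite{DV}.

\begin{lemma}\label{lem:cut}
Consider a connected ribbon graph of genus $g$ with $n$ edges and degrees at most $3$. For every integer $L\ge1$, one can delete at most $n/L+12gL$ edges, and no vertices, so that a connected planar ribbon graph remains.
\end{lemma}

\begin{proof}
Take a breadth-first spanning tree. The level of a vertex is its distance to the root, and the level of an edge is the larger of the levels of its ends. Group the levels into slabs of $L$ consecutive ones. For one of the $L$ possible offsets, at most $n/L$ edges join different slabs. Delete these edges.

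Each edge $e$ outside the tree defines a fundamental cycle $\gamma_e$ of the original graph. This cycle has at most two vertices on each level, and none beyond the level of $e$. Scan such edges in order of increasing level. Select $e$ if the class of $\gamma_e$ in the mod~$2$ homology of the closed surface is independent of the earlier classes. At most $2g$ edges are selected. For each of them, delete all edges incident with those vertices of $\gamma_e$ that lie in the slab containing the level of $e$. This removes at most $12gL$ edges.

Let $\gamma,\gamma'$ be two remaining cycles in the same slab. The cycle $\gamma$ is the sum of the fundamental cycles of its non-tree edges. So it is homologous to a sum of selected cycles $\gamma_e$ whose levels lie in this slab or in earlier ones. Each of these is disjoint from $\gamma'$. Hence the intersection form vanishes on every remaining component, and so every component has genus zero. Finally, restore deleted edges that join distinct components, one at a time, until the graph is connected. This does not raise the genus.
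\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:adm}]
Fix $a$. By \eqref{match} and Wick's theorem,
\[
\E\tr\M_a^{[v]}=\sum_g\mu_{v,g}N^{-2g},\qquad\mu_{v,g}:=3^v\sum_{\mathfrak m}w_a(\mathfrak m).
\]
Here $\mathfrak m$ runs over the isomorphism classes of connected ribbon graphs of genus $g$ with one univalent root and $v$ trivalent vertices. The weight $w_a$ is that of \eqref{weight}, with the spin of the root fixed to be $a$. We first show that, for some $A$,
\begin{equation}\label{mu}
\sum_g\mu_{v,g}N^{-2g}\le cK^v,\qquad N\ge Av.
\end{equation}

Fix $K'\in(1/u_c,K)$. Attaching a loop to the root shows that $G_{aa}\mu_{v,0}$ is at most $q(v+1)$ times the coefficient of $u^{v+1}$ in $F^{(0)}$. Hence $\mu_{v,0}\le c(K')^v$.

Let $L\ge14$, $N\ge v$, and consider first the genera $g\le v/L^2$. A graph $\mathfrak m$ has at most $2v$ edges, so Lemma~\ref{lem:cut} designates $s\le14v/L$ of them. Cut each of these in the middle. Attach to each of the $2s$ loose ends a new marked vertex carrying a loop. The result is a connected planar graph $\mathfrak m'$ with $v+2s$ trivalent vertices. A cut edge had weight at most $\Lambda$. Each new vertex, after summation over its spin, contributes at least $\min_bG_{bb}^2$. Thus $w_a(\mathfrak m)\le c^sw_a(\mathfrak m')$.

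The graph $\mathfrak m$ is recovered from $\mathfrak m'$, the set of marked vertices, and a pairing of this set. Suppose that the marked vertices hang into $r$ faces, with $l_1,\ldots,l_r$ of them in each. If a pairing turns these $r$ faces into $r'$ faces, Euler's formula gives $-2g=r'-r-s$. This is the exponent of $N$ for the same pairing in the Wick expansion of $\E\prod_i\tr\mathsf X^{l_i}$. Therefore, by \eqref{GUE} and $s\le N$,
\[
\sum_{\text{pairings}}N^{-2g}=\E\prod_{i=1}^r\tr\mathsf X^{l_i}\le\E\|\mathsf X\|^{2s}\le c^s.
\]
Altogether,
\[
\sum_{g\le v/L^2}\mu_{v,g}N^{-2g}\le\sum_{s\le14v/L}c^{s+1}\binom{v+2s}{2s}(K')^{v+2s},
\]
with $c$ independent of $L$ and $v$. For $L$ large enough, this is $\mathcal O(K^v)$. Fix such an $L$.

For the other genera, \eqref{tree} with $N=v$ gives $\sum_g\mu_{v,g}v^{-2g}\le c^v$. Hence, when $N\ge Av$,
\[
\sum_{g>v/L^2}\mu_{v,g}N^{-2g}\le A^{-2v/L^2}c^v\le K^v,
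\]
provided that $A$ is large. This proves \eqref{mu}.

Finally, H\"older's inequality for the scalar measures $z^*R_az$, $|z|=1$, gives
\[
\Big\|\int x^m\dd R_a\Big\|^{2p}\le\|R_a(\R)\|^{2p-1}\,N\tr\int x^{2pm}\dd R_a.
\]
Take square roots and then expectations. The Cauchy--Schwarz inequality, \eqref{tree} with $n=1$, and \eqref{mu} with $v=2pm+1$ yield \eqref{adm} for $m\ge2$. The case $m=0$ is contained in \eqref{tree}.
\end{proof}

\section{Asymptotic Analysis}\label{s:aa}

In this section we prove Theorem~\ref{thm:top}. We re-expand the perturbation series in a conformal variable and truncate it at an order proportional to $N$.

\subsection{Polynomials in $N^{-2}$}
The next lemma plays the role of the interpolation estimates of \cite{CGTV,CGV}.

\begin{lemma}\label{lem:Remez}
Given $A\ge1$ and $\ep>0$, there is $\delta\in(0,1/A]$ with the following property. Let $b$ be a real polynomial of degree at most $m$, $m\ge1$, such that $|b(N^{-2})|\le N^A$ for all integers $N\ge Am$. Then $|b(x^2)|\le\delta^{-1}e^{\ep m}$ for all complex $x$ with $|x|\le2\delta/m$.
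\end{lemma}

\begin{proof}
Let $1/\sigma\ge A$ be a large integer. The polynomial $p(y)=b(\sigma^2y^2/m^2)$ has degree at most $2m$. It satisfies $|p|\le P:=(m/\sigma^2)^A$ at the points $\pm m/(\sigma N)$, where $m/\sigma\le N\le m/\sigma^2$. These points divide $\{\sigma\le|y|\le1\}$ into intervals of length at most $\sigma/m$. The set $\{|p|>P\}$ has at most $4m$ components there, so its measure in $[-1,1]$ is at most $6\sigma$. Remez's inequality \cite[Theorem~5.1.1]{BE} gives
\[
\max_{[-1,1]}|p|\le P\,T_{2m}\Big(\frac{2+6\sigma}{2-6\sigma}\Big)\le Pe^{\ep m/3},
\]
where $T_{2m}$ is the Chebyshev polynomial and $\sigma=\sigma(A,\ep)$ is small. By the Bernstein--Walsh inequality, $|p(y)|\le e^{2m|y|}\max_{[-1,1]}|p|$ for complex $y$. It remains to take $|y|\le\ep/6$ and to note that $P\le c(A,\ep)e^{\ep m/3}$.
\end{proof}

\subsection{Conformal Re-expansion}
Let $K$ be admissible. The map
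\[
u=\frac{2\omega}{K(1+\omega^2)}
\]
takes the disk $|\omega|<1$ conformally onto $\Omega_K:=\C\setminus\{u\in\R:|u|\ge1/K\}$. Fix a compact set $E'\subset\Omega_K$ that is star-shaped about $0$. Choose $\ep>0$ such that $|\omega|\le e^{-4\ep}$ on $E'$.

Let $U_j$ be the Chebyshev polynomials of the second kind, with $U_{-1}=0$. Their recurrence relation gives, for $y=x/K$ and $n\ge0$,
\begin{equation}\label{Cheb}
\frac u{1-ux}=\frac2K\sum_{j=1}^n\omega^jU_{j-1}(y)+\omega^n\frac u{1-ux}\big(U_n(y)-\omega U_{n-1}(y)\big).
\end{equation}
There is an even integer $r=r(\ep)$ such that $|y|+\sqrt{y^2-1}\le\max\{e^{\ep/2},y^r\}$ for $|y|\ge1$. Hence
\begin{equation}\label{Ubound}
|U_j(y)|\le(j+1)\big(e^{\ep j/2}+y^{rj}\big),\qquad y\in\R.
\end{equation}

Let $O$ be an observable of degree $d$. Put $V_{a,0}=X_a$ and $V_{a,j}=\frac2K\int U_{j-1}(x/K)\dd R_a(x)$ for $j\ge1$. By \eqref{adm} with $p=d$, \eqref{kernel}, \eqref{Cheb}, and \eqref{Ubound}, we have, with a larger $A$,
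\begin{equation}\label{V}
\|V_{a,n}\|_d\le AN^Ae^{\ep n},\qquad
\Big\|\M_a(u)-\sum_{j=0}^n\omega^jV_{a,j}\Big\|_d\le AN^Ae^{\ep n}|\omega|^n\Upsilon(u)
\end{equation}
for $N\ge An$ and $u\in\C_+$.

The series $\sum_j\omega^jV_{a,j}$ is the formal series of $\M_a(u)$ rewritten in powers of $\omega$. By \eqref{match}, the coefficient of $\omega^n$ in $\E\,O(\sum_j\omega^jV_j)$ is therefore a real polynomial
\[
b_n(N^{-2})=\sum_{g=0}^{n+d}b_{n,g}N^{-2g},\qquad\text{and formally}\quad W_O^{(2g)}(u)=\sum_{n\ge0}b_{n,g}\omega^n.
\]

Regard $O$ as a multilinear form in its $d$ letters. It is bounded by the product of their norms. Expand the first letter to order $n$ by \eqref{V}. In the term containing $\omega^{j_1}$, expand the second letter to order $n-j_1$, and so on. This leaves at most $d(n+1)^d$ remainder terms, each carrying $|\omega|^n$ in total. Since $n\le N$, H\"older's inequality and \eqref{master} give, after enlarging $A$ again,
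\begin{equation}\label{bn}
\begin{gathered}
|b_n(N^{-2})|\le AN^Ae^{\ep n},\\
\Big|\langle O\rangle_N(u)-\sum_{j=0}^nb_j(N^{-2})\omega^j\Big|\le AN^Ae^{-3\ep n}\Upsilon(u)^d
\end{gathered}
\end{equation}
for $N\ge An$ and $u\in E'\cap\C_+$.

\subsection{Truncated Series}
Apply Lemma~\ref{lem:Remez} with $m=n+d$ to the first bound in \eqref{bn}. Cauchy's estimates then give
\begin{equation}\label{bng}
|b_{n,g}|\le ce^{2\ep n}\Big(\frac{n+d}{2\delta}\Big)^{2g}.
\end{equation}
So $\sum_nb_{n,g}\omega^n$ converges uniformly on $E'$. As $E'$ is arbitrary, $W_O^{(2g)}$ is holomorphic in $\Omega_K$. By Proposition~\ref{prop:adm}, it is holomorphic in $\Omega$. Define
\[
\Pi_N(u):=\sum_{n+d\le\delta N}b_n(N^{-2})\omega^n,
\]
which is holomorphic in $\Omega_K$.

In the difference $\Pi_N-\sum_{g<k}N^{-2g}W_O^{(2g)}$, the coefficient of $\omega^n$ is $\sum_{g\ge k}b_{n,g}N^{-2g}$ if $n+d\le\delta N$, and $-\sum_{g<k}b_{n,g}N^{-2g}$ otherwise. In both cases \eqref{bng} bounds it by $2ce^{2\ep n}((n+d)/(\delta N))^{2k}$. Hence, on $E'$,
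\begin{equation}\label{Gevrey}
\Big|\Pi_N-\sum_{g<k}\frac{W_O^{(2g)}}{N^{2g}}\Big|\le\frac{c}{(\delta N)^{2k}}\sum_{n\ge0}(n+d)^{2k}e^{-2\ep n}\le\frac{c^{k+1}(2k)!}{N^{2k}}.
\end{equation}
In particular, $|\Pi_N|\le c$. The second bound in \eqref{bn} gives, for some $\kappa>0$,
\begin{equation}\label{expO}
|\langle O\rangle_N-\Pi_N|\le ce^{-\kappa N}\Upsilon^d\qquad\text{on }E'\cap\C_+.
\end{equation}

Next, $\F_N'=q^{-1}\sum_a\langle\tr M_a^3\rangle_N$ on $\ic\R_+$, and hence in $\C_+$. Average the functions $\Pi_N$ of these $q$ observables and integrate along $[0,u]$. Call the result $\widetilde\Pi_N(u)$. It follows that the $F^{(2g)}$ are holomorphic in $\Omega$, and that \eqref{Gevrey} holds for $\widetilde\Pi_N$ and $F^{(2g)}$. Since $\Upsilon(\theta u)\le\Upsilon(u)$ for $\theta\in(0,1]$, we also get
\begin{equation}\label{expF}
|\F_N-\widetilde\Pi_N|\le ce^{-\kappa N}\Upsilon^3\qquad\text{on }E'\cap\C_+.
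\end{equation}

If $E\subset\C_+$, take $K=K_0$ and $E'\supset E$. Then $\Upsilon$ is bounded on $E$, and $e^{-\kappa N}\le(2k)!(\kappa N)^{-2k}$. So \eqref{Gevrey}--\eqref{expF} prove \eqref{main}. All the constants in this case depend only on $E$, $\Lambda$, and $d$.

\subsection{Passage to the Subcritical Interval}
Now let $E\subset\C_+\cup(-u_c,u_c)$. By Proposition~\ref{prop:adm}, there is an admissible $K$ with $E\subset\Omega_K$. Choose $E'$ to contain a neighborhood of $E$. It suffices to show that the left-hand sides of \eqref{expO} and \eqref{expF} are at most $ce^{-\kappa N/3}$ on $E$. They are continuous on $E$ by Theorem~\ref{thm:LY}, so we may assume that $N$ is large.

Write $u=x+\ic y$. If $y>0$ and $y\ge|x|N^{-2}$, then $\Upsilon(u)\le cN^2$ and the claim follows from \eqref{expO} and \eqref{expF}. The point $u=0$ is covered by continuity.

Suppose that $0\le y<|x|N^{-2}$. Let $D$ be the disk of center $x$ and radius $\theta|x|$, where $\theta\in(0,1/4]$ is fixed and so small that $D\subset E'$. The functions
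\[
\chi_1:=e^{-qN^2\widetilde\Pi_N}\,\frac{\Xi_N}{\Xi_N(0)}-1,\qquad \chi_2:=(1+\chi_1)\big(\langle O\rangle_N-\Pi_N\big)
\]
are holomorphic in $D$, because $\Xi_N\langle O\rangle_N$ is. By \eqref{crude}, they are bounded there by $e^{cN^2}$. On the chord $\{\im z=|x|N^{-2}\}$ they are at most $ce^{-\kappa N/2}$, by \eqref{expO} and \eqref{expF}.

In the part of $D$ below this chord, the circular arc has harmonic measure $\mathcal O(N^{-2})$ as seen from $u$, uniformly in $x$. The two-constants theorem therefore gives $|\chi_j(u)|\le ce^{-\kappa N/3}$. This holds on the whole vertical segment from $x$ to the chord. By continuity along this segment, $qN^2(\F_N-\widetilde\Pi_N)$ is the principal value of $\log(1+\chi_1)$. Both required bounds follow, and Theorem~\ref{thm:top} is proved. \qed

\section{Real Couplings}\label{s:real}

In this section we prove Theorem~\ref{thm:real}. We use the Khinchin--Ostrowski theorem \cite[Chapter~II]{Pri} in the following form. Let $\varphi_N$ be holomorphic in a rectangle or a half-plane and continuous up to the boundary, with $\re\varphi_N\le c$. Suppose that $\varphi_N$ has a finite limit at each point of a boundary interval. Then $\varphi_N$ converges locally uniformly inside. The non-tangential values of the limit agree with the pointwise limit almost everywhere on that interval. (The classical statement concerns bounded functions. Apply it to $1/(c+1-\varphi_N)$ and use Hurwitz's theorem.)

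Since $\F_N(-\bar u)=\overline{\F_N(u)}$, we may fix $u>0$.

\subsection{Continuation from a Subcritical Ensemble}
For scalar sources $h\in\overline\C_+^q$, let $\F_N(u,h)$ be the continuous branch of $(qN^2)^{-1}\log(\Xi_N(u,h)/\Xi_N(0))$ that equals $\F_N(u)$ at $h=0$. Put
\[
h_a(\lambda):=-\lambda-3u\ell_a^2\lambda^2,\qquad \varphi_N(\lambda):=\F_N(u,h(\lambda)),\qquad \lambda_0:=1/(6u\Lambda^2).
\]
In the quadrant $\{\im\lambda\le0,\ \re\lambda\ge-\lambda_0\}$ we have
\[
\im h_a(\lambda)=-(\im\lambda)(1+6u\ell_a^2\re\lambda)\ge0.
\]
So $\varphi_N$ is holomorphic on this closed quadrant by Theorem~\ref{thm:LY}. By \eqref{crude}, $\re\varphi_N\le c$ on its bounded subsets.

For real $\lambda\ge0$, apply \eqref{shift} with $\xi=\lambda\ell$ and $H=h(\lambda)$. The source on the right-hand side vanishes. Also, $\Xi_N(0;C^\xi)/\Xi_N(0;C)=(\det C/\det C^\xi)^{N^2/2}$. By continuity in $\lambda$, starting from $\lambda=0$, we get
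\[
\varphi_N(\lambda)=\F_N\big(u;C^{\lambda\ell}\big)+r(\lambda),
\]
where $r$ is real and does not depend on $N$.

The matrix $C^{\lambda\ell}$ is ferromagnetic, and by \eqref{uc} its critical point tends to infinity with $\lambda$. By Theorem~\ref{thm:top}, $\varphi_N(\lambda)$ converges for all large real $\lambda$. The Khinchin--Ostrowski theorem now shows that $\varphi_N$ converges inside the quadrant. It remains to reach the boundary point $\lambda=0$.

\subsection{Equicontinuity at the Boundary}
The functions $\re\F_N(u,h)$ are harmonic in $h\in\C_+^q$ and uniformly bounded above on bounded sets. We have just seen that they are bounded at an interior point. By Harnack's inequality, they are uniformly bounded on compact subsets of $\C_+^q$. By \eqref{mono}, adding $\ic$ to every $h_a$ does not increase $\re\F_N(u,h)$. Hence they are uniformly bounded on compact subsets of $\overline\C_+^q$ as well.

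The function
\[
\psi_N(\lambda):=\frac1{qN^2}\log\frac{|\Xi_N(u,h(\lambda))|}{\Xi_N(0)}
\]
is subharmonic in $\C$ and uniformly bounded above on $\{|\lambda|\le\lambda_0\}$. On the closed lower half of this disk it equals $\re\varphi_N$, so it is harmonic and uniformly bounded there. Write $\lambda=x+\ic y$. We claim that
\begin{equation}\label{Neumann}
0\le\partial_y\psi_N(x)\le c,\qquad |x|\le\lambda_0/2.
\end{equation}
The lower bound follows from \eqref{mono}, because $h_a'(x)\le0$. For the upper bound, note that $\psi_N(\bar\lambda)-\psi_N(\lambda)$ is subharmonic in the lower half-disk, is at most $c$, and vanishes on the diameter. It is therefore at most $c$ times the harmonic measure of the semicircle, which is $\mathcal O(|y|)$ for $|x|\le\lambda_0/2$. Divide by $|y|$ and let $y\to0$.

Subtract from $\psi_N$ the single-layer potential on $[-\lambda_0/2,\lambda_0/2]$ that has the same normal derivative from below. By \eqref{Neumann}, this potential has a bounded density. So it is bounded on the half-disk, and its gradient is $\mathcal O(\log(1/|y|))$. The difference extends by even reflection to a uniformly bounded harmonic function in $|\lambda|<\lambda_0/2$. Hence $|\varphi_N'(-\ic y)|\le c\log(1/y)$ for small $y>0$, and
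\[
|\varphi_N(0)-\varphi_N(-\ic y)|\le cy\log(1/y)
\]
uniformly in $N$. As $\varphi_N(-\ic y)$ converges for each $y>0$, the numbers $\F_N(u)=\varphi_N(0)$ form a Cauchy sequence.

Finally, $\re\F_N\le\frac12\log2$ on $\overline\C_+$ by \eqref{crude}, and $\F_N\to F^{(0)}$ in $\C_+$ by Theorem~\ref{thm:top}. The Khinchin--Ostrowski theorem in $\C_+$ identifies the limit with $F^{(0)}(u+\ic0)$ for almost every real $u$. \qed

\end{document}
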